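\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title[Normal values of derivatives of modular forms]{On the normality of values of derivatives of theta functions and modular forms of weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every derivative of a nonzero weight one modular form with integer coefficients, taken with respect to the nome and evaluated at $1/b$, is transcendental and normal to base $b$. In particular, if $\theta$ is Jacobi's theta function, then $\theta(1/b)\theta'(1/b)$ is base-$b$ normal for every integer $b\ge 2$. To our knowledge, these are the first values of classical special functions at rational points to be proved normal.

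The proof rests on a general property of differentiation. For every power series $F$ whose coefficients form a bounded integer sequence of zero entropy, we give a necessary and sufficient condition for $F'(1/b)$ to be base-$b$ normal.
\end{abstract}

\maketitle

\section{Introduction}

Let $b\ge 2$ be an integer, and let $0.x_1x_2x_3\dots$ be the base-$b$ expansion of the fractional part of a real number $x$. For finite strings $u$ and $w$, let $\nu_u(w)$ count the occurrences of $u$ in $w$. The number $x$ is \emph{base-$b$ normal} if
\[
\lim_{N\to\infty}\frac{\nu_u(x_1x_2\dots x_N)}{N}=b^{-|u|}
\]
for every string $u$, where $|u|$ is the length of $u$. Equivalently, $(b^nx)$ is uniformly distributed modulo $1$.

Almost every number is normal, and many examples have been constructed. Some concatenate the terms of an integer sequence \cite{Besicovitch,Champernowne,CE,DE,PV}. Others splice together long stretches of the expansions of well-chosen rationals \cite{BC,Korobov,Stoneham}. Such constructions are now flexible enough to control normality in several digital systems at once, as in the work of Jackson, Mance, and Vandehey \cite{JMV}. In all of them the number is designed to be normal. A central problem of the subject is to prove normality for a constant that arises for some other reason; see \cite{BC,V2013}, and \cite{Campbell} for a recent statement.

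In this paper we do so for a family of constants from the theory of elliptic functions. Let $\theta(z)=\sum_{n\in\Z}z^{n^2}$. Two special cases of our results are the following.

\begin{cor}\label{cor:main}
For every integer $b\ge 2$, the numbers
\[
\frac2b\,\theta(1/b)\,\theta'(1/b)=\sum_{m,n\in\Z}\frac{m^2+n^2}{b^{m^2+n^2}}
\qquad\text{and}\qquad
\prod_{n=1}^\infty\left(1-\frac1{b^n}\right)^2\cdot\sum_{n=1}^\infty\frac{n}{b^n-1}
\]
are transcendental and base-$b$ normal.
\end{cor}

For $b=10$ the first number is $0.482000364010407833600032\dots$. It is a product of two numbers in each of which almost every digit is $0$.

We identify a modular form with its Fourier expansion in the nome $z$. A \emph{weight one series} is a nonzero $F\in\Z[[z]]$ such that, for some integers $M\ge1$ and $v\ge0$, the series $z^vF(z^M)$ is a holomorphic modular form of weight one on some group $\Gamma_1(N_0)$. Examples are $\theta(z)^2$, the theta series of any positive definite integral binary quadratic form, and $\prod(1-z^n)^2$, for which we take $M=12$ and $v=1$. Our main result is as follows.

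\begin{thm}\label{thm:main}
Let $F$ be a weight one series, and let $b\ge2$ and $r\ge1$ be integers. Then $F^{(r)}(1/b)$ is transcendental and base-$b$ normal. Moreover, if each of $F_0,\dots,F_{r-1}$ is zero or a weight one series, then
\[
F_0(1/b)+F_1'(1/b)+\dots+F_{r-1}^{(r-1)}(1/b)+F^{(r)}(1/b)
\]
is base-$b$ normal.
\end{thm}

Corollary \ref{cor:main} follows on taking $r=1$ and $F=\theta^2$ or $F=\prod(1-z^n)^2$, because multiplication by a nonzero rational preserves normality \cite{Wall}. By Weyl's criterion, the second statement of the theorem shows that $F'(1/b),\dots,F^{(r)}(1/b)$ are jointly normal: the orbit of this vector under multiplication by $b$ is uniformly distributed in $\R^r/\Z^r$. The condition $r\ge1$ is needed, since we will see that $b^nF(1/b)$ is close to an integer for almost all $n$. The same method shows that for every number field $K\ne\Q$, the sum of $\mathrm N\mathfrak a/b^{\mathrm N\mathfrak a}$ over the nonzero integral ideals of $K$ is base-$b$ normal (Remark \ref{rem:ideals}).

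The coefficients of a weight one series have zero entropy, and this is the main reason for Theorem \ref{thm:main}. A sequence $(A_n)_{n\ge1}$ with finitely many values is \emph{deterministic} if for every $\epsilon>0$ there are an integer $k\ge1$ and a collection $\mathcal W$ of at most $e^{\epsilon k}$ words of length $k$ such that
\[
\{n\ge 0: A_{n+1}\dots A_{n+k}\notin\mathcal W\}
\]
has upper density at most $\epsilon$. This is the combinatorial form of complete determinism in the sense of Weiss \cite{Weiss}. Rauzy \cite{Rauzy} proved that the numbers with deterministic digits are exactly those whose addition preserves normality.

Let $\|x\|$ be the distance from $x$ to $\Z$. We say that $x$ is \emph{logarithmically aperiodic} in base $b$ if for every $C\ge1$ the set
\[
\left\{n\ge1:\ \|qb^nx\|\le C/n\ \text{ for some integer }1\le q\le C\right\}
\]
has density zero. Roughly, this says that few positions $n$ are followed by $\log_bn$ digits with a bounded period. It turns out that this is all that is needed for differentiation to carry a deterministic series to a normal number.

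\begin{thm}\label{thm:secondary}
Let $F(z)=\sum_{n\ge1}a(n)z^n$, where $a$ is a bounded deterministic sequence of integers, and let $b\ge2$. Then $F'(1/b)$ is base-$b$ normal if and only if $F(1/b)$ is logarithmically aperiodic in base $b$. In that case $F^{(r)}(1/b)$ is base-$b$ normal for every $r\ge1$.
\end{thm}

\begin{cor}\label{cor:sets}
Let $S$ be the set of squarefree positive integers, or any set of positive integers whose indicator sequence is uniformly recurrent, not periodic, and of subexponential word complexity. Then $\sum_{n\in S}n/b^n$ is base-$b$ normal for every $b\ge2$.
\end{cor}

This includes the Thue--Morse sequence, the Rudin--Shapiro sequence, and all Sturmian sequences.

Both theorems will be deduced from a result on expansions whose digits are polynomials. Let $A_1,A_2,\dots\in\Z[t]$ have degree at most $r$, where $r\ge1$. We define the \emph{sum} and the \emph{tail polynomials} of this sequence by
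\begin{equation}\label{eq:tail}
\xi=\sum_{n\ge1}\frac{A_n(n)}{b^n},\qquad P_n(t)=\sum_{i\ge1}\frac{A_{n+i}(t+i)}{b^i}\in\R[t]\quad(n\ge0).
\end{equation}
Write $[t^j]P$ for the coefficient of $t^j$ in $P$. For $C\ge1$, let $R(C)$ be the set of $n\ge1$ for which there is an integer $1\le q\le C$ with
\[
\left\|q\,[t^j]P_n\right\|\le Cn^{-j}\qquad\text{for all }1\le j\le r.
\]

\begin{thm}\label{thm:general}
Suppose that $(A_n)$ takes finitely many values and is deterministic. Then $\xi$ is base-$b$ normal if and only if $R(C)$ has density zero for every $C\ge1$.
\end{thm}

Modulo $\Z[t]$, the $P_n$ form an orbit of the toral endomorphism $P(t)\mapsto bP(t-1)$, and the $A_n$ are digits for this map. Thus Theorem \ref{thm:general} compares two digital systems at a single point. Apart from an explicit obstruction, a point that is deterministic for this map has a constant coefficient that is normal for $x\mapsto bx$.

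The closest ancestor of our argument is that of Copeland and Erd\H{o}s \cite{CE}, which builds on Besicovitch \cite{Besicovitch}. They observed that integers with badly distributed digits are so rare that they make up a negligible part of any set with $N^{1-o(1)}$ elements up to $N$. Their terms occupy disjoint sets of digit positions. In our series an unbounded number of terms overlap at a typical position, and we apply their count to the values of the tail polynomials instead. There is also recent work on operations that turn non-normal numbers into normal ones. Dayan, Ganguly, and Weiss \cite{DGW} treat irrational dilations, and Manai \cite{Manai} treats polynomial maps. Those results concern almost every point of a suitable measure, while ours concern individual numbers.

Our method ties the base to the argument: it says nothing about the ternary digits of $\theta(1/2)\theta'(1/2)$. It also does not reach modular forms of higher weight, or constants such as $\pi$, $e$, and $\sqrt2$.

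\subsection{Strings, words, and polynomials}

A \emph{string} is a finite sequence of base-$b$ digits, and a \emph{word} is a finite sequence of values of $(A_n)$. For a polynomial $P$, we let $|P|$ be the largest absolute value of a coefficient. Density means natural density, and $e(x)=e^{2\pi ix}$.

Whenever $|A_n|\le e^{o(n)}$, the series in \eqref{eq:tail} converge, and
\begin{equation}\label{eq:recursion}
A_n(t)=bP_{n-1}(t-1)-P_n(t).
\end{equation}
Since $P_0(0)=\xi$, induction gives, for all $n,i\ge0$,
\begin{equation}\label{eq:orbit}
P_{n+i}(t)\equiv b^iP_n(t-i)\pmod{\Z[t]},\qquad b^n\xi\equiv P_n(n)\pmod 1.
\end{equation}

\section{An outline of the proof of Theorem \ref{thm:main}}

Consider $\xi=\sum n\,a(n)b^{-n}$, where $a(n)$ is the number of representations of $n$ as a sum of two squares. By \eqref{eq:orbit}, the digits of $\xi$ after position $n$ are those of the fractional part of
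\[
P_n(n)=n\sum_{i\ge1}\frac{a(n+i)}{b^i}+\sum_{i\ge1}\frac{i\,a(n+i)}{b^i}.
\]
Here $n$ plays two roles. It selects the polynomial $P_n$, and it is the point at which this polynomial is evaluated. We separate the two.

For typical $n\le N$, the polynomial $P_n$ is determined to the accuracy we need by the $O(\log N)$ coefficients that follow $a(n)$. Almost all of these vanish, so only $N^{o(1)}$ essentially different polynomials occur. Now fix one such polynomial $P$. If its slope is not too close to a rational of small denominator, then the values $P(m)$, $m\le N$, are well distributed modulo $1$ down to a scale $N^{-\kappa}$. Hence at most $N^{1-\delta}$ of them begin with a badly distributed string of $\kappa\log_bN$ digits. A union bound over the polynomials leaves $N^{1-\delta+o(1)}$ bad positions. We never need to know which $n$ produce which $P$.

The slope may, however, be very close to a rational. We measure this by an integer $s$, the \emph{order} of $P_n$, and examine only about $\kappa s$ digits after position $n$. The saving is then only exponential in $s$, and $s$ may be much smaller than $\log N$. The key step is Lemma \ref{lem:type}, which shows that a tail polynomial of order $s$ is determined by just $O(s)$ terms of the sequence, lying in $r+1$ windows spaced about $\log_bN$ apart. The union bound therefore works for every large $s$ separately.

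This leaves the positions of bounded order. For modular forms, we show that these have density zero by finding an isolated nonzero coefficient in almost every interval of length $\log N/\log\log N$. For this we combine the Deligne--Serre theorem, a theorem of Matom\"aki and Radziwi\l\l, and an upper bound sieve. For $\theta^2$ a classical theorem of Hooley is enough.

\section{Preliminaries}

\subsection{Note on implicit constants}

We write $f\ll g$ for $f=O(g)$. Implicit constants may depend on $b$, on $r$, and on the sequence or series being studied. Any other dependence is shown by a subscript.

\subsection{Facts about base-$b$ expansions}

We call a string $w$ \emph{$(\epsilon,u)$-normal} if
\[
\left|\nu_u(w)-b^{-|u|}|w|\right|\le\epsilon|w|.
\]

\begin{lem}[Copeland and Erd\H{o}s \cite{CE}]\label{lem:CE}
For every string $u$ and every $\epsilon>0$ there is $\delta\in(0,1)$ such that, for all sufficiently large $\ell$, at most $b^{(1-\delta)\ell}$ strings of length $\ell$ fail to be $(\epsilon,u)$-normal.
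\end{lem}

\subsection{Facts about polynomials modulo one}\label{sec:order}

We use Weyl's inequality in the following standard form. It follows from \cite[Proposition 4.3]{GT}, on multiplying by $r!$ to pass from the binomial basis to the monomial basis. For $r=1$ it is the usual bound for a geometric sum.

\begin{lem}\label{lem:Weyl}
There is $B=B(r)\ge1$ with the following property. Suppose that $P\in\R[t]$ has degree at most $r$, that $0<\lambda<1/2$, and that $|\sum_{m=1}^Ne(P(m))|\ge\lambda N$. Then there is an integer $1\le q\le\lambda^{-B}$ with $\|q\,[t^j]P\|\le\lambda^{-B}N^{-j}$ for all $1\le j\le r$.
\end{lem}

Given $N\ge2$, put $L=\lceil\log_bN\rceil$. The \emph{order} of $P$ at scale $N$ is the least integer $s\ge0$ for which there is an integer $q$ with
\begin{equation}\label{eq:order}
1\le q\le b^s,\qquad \left\|q\,[t^j]P\right\|\le b^{s-jL}\quad(1\le j\le r).
\end{equation}
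Taking $q=1$ shows that the order is at most $rL$. If \eqref{eq:order} holds for some $s$, then it holds for all larger $s$. We set $\kappa=1/(4B)$.

\begin{lem}\label{lem:arcs}
Suppose that $P$ has order $s$ at scale $N$. Then every arc $I\subset\R/\Z$, of length $|I|$, satisfies
\[
\#\{1\le m\le N:P(m)\in I\}=N|I|+O(Nb^{-\kappa s}).
\]
The implicit constant depends only on $b$ and $r$.
\end{lem}

\begin{proof}
We may assume that $s$ is large. Let $\lambda=b^{-s/(3B)}$, and suppose that $|\sum_{m\le N}e(kP(m))|\ge\lambda N$ for some integer $1\le k\le b^{s/3}$. Lemma \ref{lem:Weyl} gives $q$ with $kq\le b^{2s/3}\le b^{s-1}$ and
\[
\left\|kq\,[t^j]P\right\|\le b^{s/3}N^{-j}\le b^{s/3+r-jL}\le b^{s-1-jL}\qquad(1\le j\le r).
\]
This contradicts the minimality of $s$. The Erd\H{o}s--Tur\'an inequality now bounds the discrepancy of $(P(m))_{m\le N}$ by $O(b^{-s/3}+s\lambda)=O(b^{-\kappa s})$.
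\end{proof}

\subsection{Facts about deterministic sequences}

We need to know that, around most positions, a deterministic sequence has low complexity at all lengths simultaneously.

\begin{lem}\label{lem:regular}
Let $(A_n)$ be deterministic and let $\eta>0$. There are collections $\mathcal W_\ell$ of words of length $2\ell$, with $\#\mathcal W_\ell\ll_\eta e^{\eta\ell}$, such that the following holds for all large $N$. All but at most $\eta N$ of the positive integers $n\le2N$ satisfy $n>\sqrt N$ and
\begin{equation}\label{eq:regular}
A_{n-\ell+1}\dots A_{n+\ell}\in\mathcal W_\ell\qquad\text{for all }1\le\ell\le\sqrt N.
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma\in(0,1/2)$ be small, and take $k$ and $\mathcal W$ from the definition of determinism with $\epsilon=\gamma^2$. Let $\mathcal W_\ell$ consist of the words of length $2\ell$ in which at most $2\gamma\ell$ of the subwords of length $k$, counted by position, lie outside $\mathcal W$.

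Let $E$ be the set of $0\le m\le3N$ with $A_{m+1}\dots A_{m+k}\notin\mathcal W$. For large $N$ we have $\#E\le4\gamma^2N$. If $\sqrt N<n\le2N$ and \eqref{eq:regular} fails, then $n$ lies in an interval $[n-\ell,n+\ell)$ in which $E$ has relative density greater than $\gamma$. A finite family of intervals has a subfamily with the same union that covers no point more than twice. So the number of exceptional $n$ is at most $\sqrt N+2\#E/\gamma\le9\gamma N$.

It remains to count $\mathcal W_\ell$. Suppose that $(A_n)$ takes $V$ values. For a word in $\mathcal W_\ell$, some residue class modulo $k$ contains the starting positions of at most $2\gamma\ell/k$ of the subwords outside $\mathcal W$. Cut the word into pieces of length $k$ along this class, leaving at most $2k$ letters at the ends. The word is determined by the class, the leftover letters, the positions and contents of the pieces outside $\mathcal W$, and the remaining pieces. Hence
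\[
\#\mathcal W_\ell\le k\,V^{2k}\cdot e^{2h(\gamma)\ell}\cdot V^{2\gamma\ell}\cdot e^{2\gamma^2\ell},
\]
where $h(\gamma)=-\gamma\log\gamma-(1-\gamma)\log(1-\gamma)$. Both claims follow when $\gamma$ is small enough in terms of $\eta$ and $V$.
\end{proof}

\subsection{Facts about sifted sets}

We call a set $\mathcal P$ of primes a \emph{Mertens set} if there are constants $\alpha>0$, called its density, and $c$ such that
\[
\sum_{p\le x,\ p\in\mathcal P}\frac1p=\alpha\log\log x+c+O\left(\frac1{\log x}\right).
\]
By the Chebotarev density theorem with its classical error term, the primes with a given Frobenius class in a finite Galois extension of $\Q$ form a Mertens set. This remains true after finitely many primes are removed.

The first result we need is the usual upper bound sieve \cite[Theorem 2.2]{HR}.

\begin{lem}\label{lem:sieve}
For each prime $p\le x$, choose $\omega(p)\le\min(2,p-1)$ residue classes modulo $p$. The number of positive integers up to $x$ that avoid all the chosen classes is $O\big(x\prod_{p\le x}(1-\omega(p)/p)\big)$, with an absolute implicit constant.
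\end{lem}

The second is a special case of \cite[Corollary 1.2(i)]{MR}.

\begin{lem}[Matom\"aki and Radziwi\l\l]\label{lem:MR}
Let $\mathcal P$ be a Mertens set, and let $\mathcal M$ be the set of positive integers all of whose prime factors lie in $\mathcal P$. Put
\[
\Delta(X)=\prod_{p\le X,\ p\notin\mathcal P}\left(1-\frac1p\right).
\]
There is $c_0>0$, depending on $\mathcal P$, such that for $2\le h_0\le X$ the interval $(x,x+h_0/\Delta(X)]$ contains more than $c_0h_0$ elements of $\mathcal M$ for all but $O_{\mathcal P}(Xh_0^{-1/4})$ integers $x\in[X,2X]$.
\end{lem}

\section{Proof of Theorem \ref{thm:general}}

\subsection{Initial set-up}

Let $N$ be large, let $L=\lceil\log_bN\rceil$, and let $K=16r$. By the \emph{order} of a position $n$ we mean the order of $P_n$ at scale $N$. For $\sqrt N<n\le N$ and $1\le s\le rL$, the \emph{$s$-type} of $n$ is the list of the $r+1$ words
\[
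A_{n+jL-Ks+1}\dots A_{n+jL+Ks},\qquad 0\le j\le r.
\]
These are defined because $Ks\le\sqrt N$ when $N$ is large.

Let $\eta>0$ be a parameter, to be chosen independently of $N$. Call $n\le N$ \emph{typical} if each of $n,n+L,\dots,n+rL$ satisfies the conclusion of Lemma \ref{lem:regular}. Then all but $(r+1)\eta N$ positions $n\le N$ are typical, and
\begin{equation}\label{eq:types}
\#\{s\text{-types of typical positions}\}\ll_\eta e^{(r+1)K\eta s}.
\end{equation}

Since the $A_n$ are bounded, we also have the following estimate. If $A_{n+i}=A_{n'+i}$ for $1\le i\le k$, then
\begin{equation}\label{eq:close}
|P_n-P_{n'}|\ll\sum_{i>k}i^rb^{-i}\ll b^{-k/2}.
\end{equation}

\subsection{Recovering a tail polynomial from its type}

\begin{lem}\label{lem:type}
Let $s\le rL$ be larger than a suitable constant, which depends only on $b$, $r$, and the sequence. If $n$ and $n'$ have order at most $s$ and the same $s$-type, then
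\[
|P_n(m)-P_{n'}(m)|\ll b^{-s}\qquad\text{for all }0\le m\le N.
\]
\end{lem}

\begin{proof}
Write $P_n-P_{n'}=D=\sum_{j=0}^rd_jt^j$. Since $N\le b^L$, it suffices to show that
\begin{equation}\label{eq:goal}
|d_j|\ll b^{-s-jL}\qquad(0\le j\le r).
\end{equation}
The first words of the two types agree, so \eqref{eq:close} gives
\begin{equation}\label{eq:first}
|D|\ll b^{-8rs}.
\end{equation}
This proves \eqref{eq:goal} for $j=0$, and for all $j$ if $L\le4s$. So assume that $L>4s$.

By \eqref{eq:order}, there are positive integers $q,q'\le b^s$ and integers $p_j,p'_j$ such that
\[
\left|[t^j]P_n-\frac{p_j}q\right|\le b^{s-jL},\qquad\left|[t^j]P_{n'}-\frac{p_j'}{q'}\right|\le b^{s-jL}\qquad(1\le j\le r).
\]
Here $b^{s-jL}\le b^{-3s}$. Together with \eqref{eq:first}, this gives $|p_j/q-p_j'/q'|\ll b^{-3s}$. Distinct fractions with these denominators differ by at least $b^{-2s}$. As $s$ is large, the two fractions are equal, and therefore
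\begin{equation}\label{eq:second}
|d_j|\le2b^{s-jL}\qquad(1\le j\le r).
\end{equation}

We gain the missing factor $b^{-2s}$ from the other words of the type. Fix $1\le j\le r$ and put $i=jL-2s>0$. The $Ks$ terms of the sequence that follow position $n+i$ agree with those that follow $n'+i$, so $|P_{n+i}-P_{n'+i}|\ll b^{-8s}$ by \eqref{eq:close}. By \eqref{eq:orbit}, this difference is congruent to $b^iD(t-i)$ modulo $\Z[t]$. On the other hand, \eqref{eq:second} gives
\begin{align*}
[t^j]\,b^iD(t-i)&=b^id_j+b^i\sum_{k=j+1}^r\binom kj(-i)^{k-j}d_k\\
&=b^id_j+O\left(L^rb^{-s-L}\right)=b^id_j+O\left(b^{-3s}\right),
\end{align*}
where we used $L^rb^{-L}\ll b^{-L/2}\le b^{-2s}$. It follows that $\|b^id_j\|\ll b^{-3s}$. By \eqref{eq:second} we have $|b^id_j|\le2b^{-s}\le1/2$, so in fact $|b^id_j|\ll b^{-3s}$. This is \eqref{eq:goal}.
\end{proof}

\subsection{The condition is sufficient}

Assume that every $R(C)$ has density zero, and let $0.x_1x_2\dots$ be the expansion of the fractional part of $\xi$. Fix a string $u$ and $\epsilon>0$, and take $\delta$ from Lemma \ref{lem:CE}. Choose $\eta$ so small that
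\[
(r+1)\eta\le\epsilon\qquad\text{and}\qquad e^{(r+1)K\eta}\le b^{\delta\kappa/2}.
\]
Let $s_0$ be a large constant, chosen after $\eta$ and independently of $N$. Put $\ell(s)=\lfloor\kappa s\rfloor$. We call $n\le N$ \emph{good} if it is typical, its order $s$ is at least $s_0$, and the string $x_{n+1}\dots x_{n+\ell(s)}$ is $(\epsilon,u)$-normal.

We claim that at most $3\epsilon N$ positions $n\le N$ are not good, once $N$ is large. At most $\epsilon N$ positions are not typical. A position $n\le N$ of order less than $s_0$ lies in $R(b^{s_0})$, because $n\le b^L$. There are therefore $o(N)$ such positions.

Now fix $s$ with $s_0\le s\le rL$, and write $\ell=\ell(s)$. Consider the typical positions that have order exactly $s$ and a given $s$-type, and let $n^*$ be one of them. If $n$ is any of them, then \eqref{eq:orbit} and Lemma \ref{lem:type} give
\begin{equation}\label{eq:freeze}
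\|b^n\xi-P_{n^*}(n)\|\le|P_n(n)-P_{n^*}(n)|\ll b^{-s}.
\end{equation}
For large $s_0$ the left side is thus at most $b^{-\ell}$. If $n$ is not good, then by Lemma \ref{lem:CE} the fractional part of $b^n\xi$ lies in one of at most $b^{(1-\delta)\ell}$ fixed intervals of length $b^{-\ell}$. So $P_{n^*}(n)$ lies in one of at most $b^{(1-\delta)\ell}$ fixed arcs of length $3b^{-\ell}$. The polynomial $P_{n^*}$ does not depend on $n$ and has order $s$. By Lemma \ref{lem:arcs}, the number of such $n$ is
\[
\ll b^{(1-\delta)\ell}\,N\left(b^{-\ell}+b^{-\kappa s}\right)\ll Nb^{-\delta\kappa s}.
\]
Summing over the types by \eqref{eq:types}, and then over $s$, we find that the number of typical positions of order at least $s_0$ that are not good is
\[
\ll_\eta N\sum_{s\ge s_0}b^{-\delta\kappa s/2}.
\]
This is at most $\epsilon N$ when $s_0$ is large, which proves the claim. We also take $s_0$ large enough that $\ell(s_0)\ge|u|/\epsilon$.

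We finish with a covering argument of the kind used by Katznelson and Weiss \cite{KW} to prove the ergodic theorem. Start at $n=1$. If $n$ is good and has order $s$, cut off the string $x_{n+1}\dots x_{n+\ell(s)}$ and move to $n+\ell(s)$. Otherwise discard $x_{n+1}$ and move to $n+1$. Stop when $n\ge N$. Since $\ell(s)\ll\log N$, this covers all but $3\epsilon N+O(\log N)$ digits of $x_1\dots x_N$ by disjoint $(\epsilon,u)$-normal substrings, each of length at least $|u|/\epsilon$.

An occurrence of $u$ that is not contained in one of these substrings starts at an uncovered digit or among the last $|u|$ digits of a substring. There are at most $4\epsilon N+O(\log N)$ such occurrences. Hence
\[
\left|\nu_u(x_1\dots x_N)-b^{-|u|}N\right|\le8\epsilon N+O(\log N).
\]
As $u$ and $\epsilon$ were arbitrary, $\xi$ is base-$b$ normal.

\subsection{The condition is necessary}

Assume that $\xi$ is base-$b$ normal. Fix $C\ge1$ and $\epsilon\in(0,1)$. Every element of $R(C)\cap(\epsilon N,N]$ has order at most a constant $s_1=s_1(C,\epsilon)$, because $n^{-j}\le(b/\epsilon)^rb^{-jL}$ on this interval. Choose $\eta$ with $(r+1)\eta\le\epsilon$ and $e^{(r+1)K\eta}\le b^{1/2}$, and fix a large $s\ge s_1$.

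By \eqref{eq:types}, the typical positions of order at most $s_1$ have $O_\eta(b^{s/2})$ different $s$-types. Choose one such position $n^*$ of each type. By \eqref{eq:order} we can write $P_{n^*}=G/q+E$, where $G\in\Z[t]$, $q\le b^{s_1}$, and $|E'(t)|\ll b^{s_1}/N$ for $0\le t\le N$.

Divide $(0,N]$ into $b^s$ intervals of equal length, and let $J$ be one of them. As $m$ runs over the integers of $J$, the values $P_{n^*}(m)$ stay in $q$ arcs of length $O(b^{s_1-s})$. The estimate \eqref{eq:freeze} applies here too. So if $n\in J$ is typical and of order at most $s_1$, then $b^n\xi$ lies in a fixed union of $O_\eta(b^{s_1+s/2})$ arcs, whose total length is $O_\eta(b^{2s_1-s/2})$.

Since $s$ is fixed and $\xi$ is normal, the discrepancy of $(b^n\xi)_{n\in J}$ tends to $0$ as $N\to\infty$. Summing over $J$, we see that $R(C)$ has upper density at most $2\epsilon+O_\eta(b^{2s_1-s/2})$. Letting $s\to\infty$ and then $\epsilon\to0$ completes the proof of Theorem \ref{thm:general}.

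\section{Proof of Theorem \ref{thm:secondary}}

For an integer sequence $a$ with $|a(n)|\le e^{o(n)}$ and generating function $F$, we put
\begin{equation}\label{eq:y}
y_n=\sum_{i\ge1}\frac{a(n+i)}{b^i},\qquad\text{so that}\qquad y_n\equiv b^nF(1/b)\pmod1.
\end{equation}
If $[t^r]A_n=a(n)$ for all $n\ge 1$, then $[t^r]P_n=y_n$. In particular, if $F(1/b)$ is logarithmically aperiodic, then every $R(C)$ has density zero. For $r=1$ these two conditions are identical.

Now apply Theorem \ref{thm:general} to $A_n(t)=a(n)\,t(t-1)\cdots(t-r+1)$. This sequence is deterministic, and its sum is $b^{-r}F^{(r)}(1/b)$. Multiplication by $b^r$ only shifts the digits, so Theorem \ref{thm:secondary} follows.

\begin{proof}[Proof of Corollary \ref{cor:sets}]
Let $a$ be the indicator of $S$. A sequence of subexponential word complexity is deterministic by definition. The indicator of the squarefree integers differs on a set of upper density at most $1/Y$ from the periodic indicator of the set $S_Y$ of integers divisible by no $p^2$ with $p\le Y$. So, outside a set of positions of upper density $Y^{-1/2}$, its words of length $k$ differ in at most $kY^{-1/2}$ places from one of $O_Y(1)$ words. Taking $Y$ and then $k$ large shows that it too is deterministic.

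Fix $C$. The rationals in $[0,1]$ with denominator at most $C$ have finitely many base-$b$ expansions in total. Choose $T$ so that all of them have period $T$ after their first $T$ digits. By compactness, for each $k$, any digit sequence whose value is close enough to one of these rationals shares its first $T+k$ digits with one of these expansions. Since $y_n=0.a(n+1)a(n+2)\dots$, any large $n$ with $\|qy_n\|\le C/n$ for some $q\le C$ has the property that
\[
a(n+T+1)\dots a(n+T+k)\text{ has period }T.
\]
It suffices to show that the upper density of the $n$ with this property tends to $0$ as $k\to\infty$.

A uniformly recurrent sequence that is not periodic has no such subword when $k$ is large. In the squarefree case, take a prime $p\nmid T$. Every progression of $p^2$ terms with difference $T$ contains a multiple of $p^2$, so for large $k$ such a subword consists of zeros. For $k$ large in terms of $Y$, every interval of length $k$ contains at least $k/2$ elements of $S_Y$. By Markov's inequality, the runs of $k$ zeros therefore start on a set of upper density at most $2/Y$.
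\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Unbounded coefficients}

The coefficients of a weight one series are unbounded, so we first need to carry. Call a sequence $(A_n)$ of integers, or of integer polynomials of degree at most $r$, \emph{sparse} if
\[
\sum_{n\le N}\log(1+|A_n|)=o(N).
\]
A sparse sequence vanishes outside a set of density zero and satisfies $|A_n|\le e^{o(n)}$. To check sparsity we will use the inequality
\begin{equation}\label{eq:log}
\log(1+|a|)\le\mathbf 1_{a\ne0}\log(1+Y)+|a|/Y\qquad(Y\ge1).
\end{equation}

\begin{lem}\label{lem:small}
If $(A_n)$ is sparse, then $\{n:|P_n|>\epsilon\}$ has density zero for every $\epsilon>0$. In particular, the same holds for $\{n:|y_n|>\epsilon\}$ when $a$ is a sparse integer sequence.
\end{lem}

\begin{proof}
Fix $k\ge 1$. If $|A_{n+i}|\le b^{(i-k)/2}$ for all $i\ge1$, then $|P_n|\ll b^{-k/2}$. A nonzero term $A_m$ violates this inequality only for $m-k-2\log_b|A_m|<n<m$. For $n\le N$ and $N$ large, only terms with $m\le2N$ can do so. The number of exceptional $n\le N$ is therefore at most
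\[
\sum_{m\le2N,\ A_m\ne0}\left(k+2\log_b|A_m|\right)=o(N).
\]
Take $k$ large. The last statement is the case of constant polynomials.
\end{proof}

\begin{prop}\label{prop:sparse}
Suppose that $(A_n)$ is sparse and that $\sum_{n\ge1}b^{-n}[t^r]A_n$ is logarithmically aperiodic in base $b$. Then $\sum_{n\ge1}A_n(n)b^{-n}$ is base-$b$ normal.
\end{prop}

\begin{proof}
Obtain $Z_n\in\Z[t]$ from $P_n$ by rounding each coefficient to a nearest integer. Put $\tilde P_n=P_n-Z_n$ and
\[
\tilde A_n(t)=b\tilde P_{n-1}(t-1)-\tilde P_n(t)=A_n(t)-bZ_{n-1}(t-1)+Z_n(t),
\]
where the second equality is \eqref{eq:recursion}. The first expression shows that $\tilde A_n$ is bounded. The second shows that it lies in $\Z[t]$ and, by Lemma \ref{lem:small}, that it vanishes outside a set of density zero. Hence $(\tilde A_n)$ takes finitely many values and is deterministic.

The series in \eqref{eq:tail} for $(\tilde A_n)$ telescope, so its tail polynomials are the $\tilde P_n$. These are congruent to the $P_n$ modulo $\Z[t]$. Thus the two sequences have the same sets $R(C)$, and their sums differ by an integer. The sets $R(C)$ have density zero by the remark after \eqref{eq:y}, and Theorem \ref{thm:general} applies.
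\end{proof}

\subsection{Sums of two squares}

Before treating general forms, we give a short proof of the normality of the derivatives of $\theta^2$ which does not use Lemma \ref{lem:MR}. Write $\theta(z)^2=\sum a(n)z^n$. The sequence $a$ is nonnegative, has bounded mean, and is supported on the sums of two squares $s_1<s_2<\cdots$, which have density zero. So it is sparse, by \eqref{eq:log} with $Y$ a large constant.

Hooley \cite{Hooley} proved that $\sum_{s_i\le x}(s_{i+1}-s_i)^\gamma\ll_\gamma x(\log x)^{(\gamma-1)/2}$ for $1\le\gamma<5/3$. Taking $\gamma=3/2$, we see that for all but $O(N(\log N)^{-1/4})$ integers $n\in[N,2N]$ there is a sum of two squares in $(n,n+\frac12\log_bN]$. For these $n$ we have $y_n\ge N^{-1/2}$. Fix $C$. By Lemma \ref{lem:small}, we also have $y_n\le1/(2C)$ with $o(N)$ exceptions. For the remaining $n$ and all $1\le q\le C$,
\[
\|qy_n\|=qy_n\ge N^{-1/2}>C/n
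\]
once $N$ is large. So $\theta(1/b)^2$ is logarithmically aperiodic, and Proposition \ref{prop:sparse} applies to $A_n(t)=a(n)\,t(t-1)\cdots(t-r+1)$.

\subsection{Finding isolated coefficients}

In general the coefficients change sign and might cancel in $y_n$. We rule this out by finding nonzero coefficients with no close nonzero neighbor. We say that $F(z)=\sum a(n)z^n\in\Z[[z]]$ is \emph{sifted} if, for some integers $M\ge1$ and $v\ge0$, the coefficients $c(m)$, $m\ge 1$, of $z^vF(z^M)$ satisfy the following conditions.
\begin{enumerate}
\item[(A)] We have $\sum_{m\le x}|c(m)|\ll x(\log x)^{C_0}$ for some constant $C_0\ge 0$.
\item[(B)] There is a Mertens set $\mathcal Q$ such that $c(m)=0$ whenever some $p\in\mathcal Q$ divides $m$ exactly once.
\item[(C)] There are a Mertens set $\mathcal P$ and an integer $m_0\ge1$ such that $c(m_0m)\ne0$ whenever all prime factors of $m$ lie in $\mathcal P$.
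\end{enumerate}

\begin{lem}\label{lem:isolated}
Assume \textup{(A)}, \textup{(B)}, and \textup{(C)}. Then $c$ is sparse. Moreover, let $H=\log X/\log\log X$. For all but $o(X)$ integers $x\in[X,2X]$, there is $m\in(x,x+H]$ such that
\[
c(m)\ne0\qquad\text{and}\qquad c(m+h)=0\quad\text{for }0<|h|\le(\log\log X)^3.
\]
\end{lem}

\begin{proof}
Let $\alpha$ and $\beta$ be the densities of $\mathcal P$ and $\mathcal Q$, and put $W=(\log X)^2$. Only $O(X/W)$ positive integers up to $4X$ are divisible by the square of a prime larger than $W$. By (B), any other $m\le4X$ with $c(m)\ne0$ has no prime factor $p\in\mathcal Q$ with $p>W$. So Lemma \ref{lem:sieve} gives
\[
\#\{m\le X:c(m)\ne0\}\ll\frac XW+X\left(\frac{\log\log X}{\log X}\right)^\beta.
\]
Sparsity follows from (A) and \eqref{eq:log} with $Y=(\log X)^{C_0+1}$.

Let $\mathcal M$ and $\Delta=\Delta(X)\asymp(\log X)^{\alpha-1}$ be as in Lemma \ref{lem:MR}. Note that $H\Delta\to\infty$. Apply that lemma at scale $X/m_0$ to the intervals of length $H/(2m_0)$ that start at $\lceil x/m_0\rceil$. We find that for all but $o(X)$ integers $x\in[X,2X]$, the interval $(x,x+H]$ contains $\gg H\Delta$ elements of $m_0\mathcal M$. By (C), $c$ is nonzero at each of them.

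Call an element $m_0m\in(X,3X]$ of $m_0\mathcal M$ \emph{crowded} if $c(m_0m+h)\ne0$ for some $0<|h|\le(\log\log X)^3$. Fix such an $h$. With $O(X/W)$ exceptions, the corresponding integers $m$ avoid the class $0$ modulo every prime $p\notin\mathcal P$, and avoid the class $-h/m_0$ modulo every $p\in\mathcal Q$ with $p>W$. For large $X$ the latter class is defined and nonzero, because $W>\max(m_0,|h|)$. By Lemma \ref{lem:sieve}, and after summing over $h$, the number of crowded elements is
\[
\ll(\log\log X)^3\left(\frac XW+X\Delta\left(\frac{\log\log X}{\log X}\right)^\beta\right)=o(X\Delta).
\]
So the interval $(x,x+H]$ contains $o(H\Delta)$ crowded elements on average over $x\in[X,2X]$. By Markov's inequality, all but $o(X)$ of these intervals contain an element of $m_0\mathcal M$ that is not crowded.
\end{proof}

\begin{prop}\label{prop:sifted}
If $F$ is sifted, then its coefficient sequence is sparse, and $F(1/b)$ is logarithmically aperiodic in base $b$ for every $b\ge2$.
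\end{prop}

\begin{proof}
We have $a(n)=c(Mn+v)$, so $a$ is sparse. Let $N$ be large, and put $X=MN$, $H=\log X/\log\log X$, and $k=\lceil(\log\log X)^2\rceil$. Apply Lemma \ref{lem:isolated} at $x=M(n+k)+v$, and recall that $c$ vanishes off the class $v$ modulo $M$. For all but $o(N)$ integers $n\in[N,2N]$, we obtain an $m$ with
\[
n+k<m\le n+k+H,\qquad a(m)\ne0,\qquad a(m+h)=0\quad(0<|h|\le k).
\]
By (A), we have $\sum_{j\le3N}(|a(j)|+|y_j|)\ll N(\log N)^{C_0}$. After discarding another $O(HN(\log N)^{C_0}b^{-k/2})=o(N)$ values of $n$, we may therefore assume that $|a(j)|+|y_j|\le b^{k/2}$ for all $n\le j\le n+2k+H$.

For such $n$ we have $|y_m|=b^{-k}|y_{m+k}|\le1/2$ and $y_{m-k-1}=b^{-k-1}(a(m)+y_m)$. Since $a(m)$ is a nonzero integer, it follows that
\[
\tfrac12b^{-k-1}\le|y_{m-k-1}|\le b^{-k/2}.
\]
Fix $C$. For large $N$ and $1\le q\le C$, this gives $\|qy_{m-k-1}\|\ge\frac12b^{-k-1}$. But $y_{m-k-1}\equiv b^{m-k-1-n}y_n\pmod1$, and the exponent is nonnegative. Hence
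\[
\|qy_n\|\ge\tfrac12b^{n-m}\ge\tfrac12b^{-k-H}=N^{-o(1)}>C/n.
\]
This holds for all but $o(N)$ integers $n\in[N,2N]$, which proves the proposition.
\end{proof}

\subsection{Checking the conditions for modular forms}

The use of complex conjugation in the next lemma comes from the proof that weight one forms are lacunary; see \cite{DS,Serre}. We write $\tau$ for the divisor function.

\begin{lem}\label{lem:modular}
Every weight one series is sifted.
\end{lem}

\begin{proof}
Let $f=\sum c(m)z^m$ be a nonzero form of weight one on $\Gamma_1(N_0)$. It is a linear combination of forms $g(z^d)$, where $d\mid N_0$ and $g$ is a normalized cuspidal newform or a primitive Eisenstein series of level dividing $N_0$ \cite[Theorems 4.8.1 and 5.8.3]{DiS}. So for $m\ge1$ we have
\[
c(m)=\sum_{g,d}\gamma_{g,d}\,\lambda_g(m/d),
\]
where the $\lambda_g$ are the Fourier coefficients of $g$, taken to be zero at nonintegers.

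For each $g$, the series $\sum_{m\ge 1}\lambda_g(m)m^{-s}$ is the Artin $L$-function of an odd two-dimensional complex representation $\rho_g$ of $\mathrm{Gal}(\overline\Q/\Q)$. For cusp forms this is the theorem of Deligne and Serre \cite[Theorems 4.1 and 4.6]{DS}. For Eisenstein series, $\rho_g$ is a sum of two characters of opposite parity. In particular, $\lambda_g$ is multiplicative and $|\lambda_g(m)|\le\tau(m)$, which gives (A).

Choose a finite Galois extension of $\Q$ through which all the $\rho_g$ factor. Let $\mathcal Q$ consist of the unramified primes $p\nmid N_0$ whose Frobenius class contains complex conjugation. Since $\rho_g$ is odd, complex conjugation has trace zero, so $\lambda_g(p)=0$ for every $g$ and every $p\in\mathcal Q$. This gives (B).

Finally, $f$ is not constant, so there is $m_0\ge1$ with $c(m_0)\ne0$. Let $\mathcal P$ consist of the primes $p\nmid m_0N_0$ that split completely. If all prime factors of $m$ lie in $\mathcal P$, then $\lambda_g(m)=\tau(m)$ for every $g$, and hence $c(m_0m)=\tau(m)c(m_0)\ne0$. This gives (C).
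\end{proof}

We can now prove the normality statements of Theorem \ref{thm:main}. Put $F_r=F$, write $F_j=\sum a_j(n)z^n$, and let
\[
A_n(t)=\sum_{j=0}^rb^ja_j(n)\,t(t-1)\cdots(t-j+1).
\]
Then $\sum_{n\ge1}A_n(n)b^{-n}$ differs from $\sum_jF_j^{(j)}(1/b)$ by an integer. By Lemma \ref{lem:modular} and Proposition \ref{prop:sifted}, each $a_j$ is sparse, and so $(A_n)$ is sparse. The same results, applied to the weight one series $b^rF$, show that $\sum_{n\ge 1} b^{-n}[t^r]A_n$ is logarithmically aperiodic. Normality follows from Proposition \ref{prop:sparse}.

\begin{rem}\label{rem:ideals}
Let $c(m)$ count the ideals of norm $m$ in a number field of degree $d\ge2$. Then \textup{(A)} holds because $c(m)\le\tau(m)^d$, and \textup{(C)} holds with $m_0=1$ and the completely split primes. The Galois group of the normal closure acts transitively on the $d$ embeddings, so by Jordan's theorem some element has no fixed point. The primes with this Frobenius class have $c(p)=0$, which gives \textup{(B)}. Hence $\sum m\,c(m)b^{-m}$ is base-$b$ normal, as claimed in the introduction.
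\end{rem}

\subsection{Transcendence}

Let $f(z)=z^vF(z^M)$ be the modular form attached to $F$, let $z_0=b^{-1/M}$, and let $\partial=z\,d/dz$. Nesterenko \cite{Nesterenko} proved that the values of the Eisenstein series $E_2,E_4,E_6$ at an algebraic nome in the punctured unit disc are algebraically independent. So $E_2(z_0)$ is transcendental over the algebraic closure $\mathbb K\subset\mathbb C$ of $\Q(E_4(z_0),E_6(z_0))$.

A modular form $g$ on $\Gamma_1(N_0)$ is integral over $\mathbb C[E_4,E_6]$. Suppose that $g$ has rational Fourier coefficients. Applying a $\Q$-linear map $\mathbb C\to\Q$ that fixes $1$ to the coefficients of a monic equation for $g$, we see that $g$ is integral over $\Q[E_4,E_6]$. Thus $g(z_0)\in\mathbb K$.

If $g$ has weight $k$, then $\partial g-kE_2g/12$ is a modular form of weight $k+2$, and we also have $\partial E_2=(E_2^2-E_4)/12$. By induction, $\partial^jf$ is a polynomial of degree $j$ in $E_2$ whose coefficients are modular forms with rational Fourier coefficients, the leading one being $j!\,12^{-j}f$.

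Now $F^{(r)}(1/b)$ is a linear combination of the numbers $(\partial^jf)(z_0)$, $0\le j\le r$, with algebraic coefficients, and the coefficient for $j=r$ is nonzero. Also $f(z_0)=z_0^vF(1/b)\ne0$, since $0$ is not logarithmically aperiodic. So $F^{(r)}(1/b)$ is the value at $E_2(z_0)$ of a polynomial of degree $r\ge1$ over $\mathbb K$, and it is therefore transcendental. This proves Theorem \ref{thm:main}.

\end{document}
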